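\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Vg}{\mathcal V}
\newcommand{\Dg}{\mathcal D}
\newcommand{\Ig}{\mathcal I}
\newcommand{\sg}{\mathfrak s}
\newcommand{\qg}{\mathfrak q}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{On the relaxation time of some Stokes-Coriolis operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Stokes-Coriolis operator in a bounded container with no-slip walls, as the Ekman number $E$ tends to zero. Boundary layer theory gives each inertial mode a lifetime of order $E^{-1/2}$. We prove that the time needed for all disturbances to decay is longer. It is at least $cE^{-3/5}$ in every smooth container, and it is exactly of order $E^{-3/5}$ in the ball. In an upright cylinder of unit height it is of order $E^{-2/3}$, and the spectral gap is asymptotic to $3\kappa_1^{1/3}E^{2/3}$, where $\kappa_1$ is the first Dirichlet eigenvalue of the cross-section.
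\end{abstract}

\section{Introduction}
\subsection{The Stokes-Coriolis operator}
We consider a viscous incompressible fluid filling a bounded Lipschitz domain $\Omega\subset\R^3$ which rotates about the vertical vector $e_3$. In suitable units, small departures from rigid rotation obey
\begin{equation}\label{eq:SC}
\partial_tu-\ep^2\Delta u+e_3\times u+\nabla p=0\,,\quad \Div u=0\,,\quad u|_{\partial\Omega}=0\,,
\end{equation}
where $E=\ep^2$ is the Ekman number. Let $\Vg$ be the space of divergence free fields in $H^1_0(\Omega,\C^3)$, and let $\mathcal H$ be its closure in $L^2$. We write $\|\cdot\|$ for $L^2$ and $\ell^2$ norms, take inner products linear in the first argument, and set
\[
\sg_\Lambda(u,w)=\ep^2\la\nabla u,\nabla w\ra+\la e_3\times u,w\ra-\Lambda\la u,w\ra\,.
\]
The restriction of $\sg_0$ to $\Vg$ defines a maximally accretive operator $S_\ep$ in $\mathcal H$. It has a compact resolvent and commutes with complex conjugation. The solution of \eqref{eq:SC} is $e^{-tS_\ep}u(0)$, and our aim is to find the \emph{relaxation time}
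\[
T_\ep=\inf\{t>0\,:\,\|e^{-tS_\ep}\|\le1/2\}\,.
\]
Let $R_\ep=\sup_{\lambda\in\R}\|(S_\ep-i\lambda)^{-1}\|$. Wei's theorem on maximally accretive operators \cite{Wei} states that $\|e^{-tS_\ep}\|\le e^{\pi/2-t/R_\ep}$. Since also $R_\ep\le\int_0^\infty\|e^{-tS_\ep}\|\,dt$, we have
\begin{equation}\label{eq:TR}
R_\ep/2\le T_\ep\le3R_\ep\,.
\end{equation}

How an arbitrary initial state returns to rigid rotation is the question addressed by Greenspan, for the sphere in \cite{G64} and for general containers in \cite{G65}, following \cite{GH}. In his formal theory each inviscid mode is damped by its Ekman layer at a rate of order $E^{1/2}$. This is the origin of the rule that a contained fluid relaxes in the time $E^{-1/2}$. The expansion is, however, made one mode at a time. To our knowledge it has remained open whether the rule holds for $T_\ep$, and the order of $T_\ep$ has not been determined for any bounded container.

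\subsection{Main statements}
Our first result shows that the rule fails for $T_\ep$ in every smooth container.
\begin{theorem}\label{thm:gen}
Let $\partial\Omega$ be of class $C^\infty$. There exist positive $c$ and $\ep_0$ such that $T_\ep\ge c\,\ep^{-6/5}$ for all $0<\ep<\ep_0$.
\end{theorem}
The exponent is attained in the spherical container.
\begin{theorem}\label{thm:ball}
Let $\Omega$ be the unit ball. There exist positive $c$, $C$ and $\ep_0$ such that, for all $0<\ep<\ep_0$,
\[
c\,\ep^{-6/5}\le T_\ep\le C\ep^{-6/5}\,.
\]
\end{theorem}
Flat lids make the relaxation slower still, and the delay is then visible in the spectrum.
\begin{theorem}\label{thm:cyl}
Let $\Omega=\mathcal O\times(0,1)$, where $\mathcal O\subset\R^2$ is bounded, connected and smooth. Let $\kappa_1$ be the first eigenvalue of the Dirichlet Laplacian in $\mathcal O$. Then
\[
\lim_{\ep\to0}\ep^{-4/3}\inf\Re\,\sigma(S_\ep)=\lim_{\ep\to0}\ep^{-4/3}R_\ep^{-1}=3\kappa_1^{1/3}\,.
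\]
In particular, $T_\ep$ is of order $\ep^{-4/3}$.
\end{theorem}
\begin{remark}
The slowly decaying fields depend on $E$: their vertical wavelength is of order $E^{1/5}$ in Theorem \ref{thm:gen} and $E^{1/6}$ in Theorem \ref{thm:cyl}. There is thus no conflict with Greenspan's expansion of a fixed mode. We do not determine the spectral gap of the ball, nor the order of $T_\ep$ in other smooth containers.
\end{remark}

Ekman damping has been justified between flat plates in \cite{GM,Ma} (see also \cite{CDGG}), in a cylinder in \cite{BDG}, and over certain topographies in \cite{CFG,JDG}. These works follow given data on the Ekman time scale, and do not estimate the norm of the semigroup. Forcing at the inertial frequency, which produces a thicker boundary layer, is studied in \cite{DS}. For the circular cylinder, formal damping rates of individual modes are compared with computed eigenvalues in \cite{KB}. The value in Theorem \ref{thm:cyl} can be guessed by minimizing such a formal rate over all modes, but a proof requires uniform estimates.

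Our starting point is the work of Almog and Helffer \cite{AH} on the Bloch-Torrey operator $-\ep^2\Delta+{\bf b}(x)\times$. They diagonalize the skew-symmetric potential and observe that slowly decaying fields point along its kernel. Eliminating the other two components, they obtain a scalar problem that fixes the spectral gap. The operator $S_\ep$ is the restriction of such an operator to divergence free fields, and we apply their idea to the kernel of $e_3\times{}-\,i$. From \cite{AH} we also take the use of the Fourier transform to reach a one-dimensional problem, and the method of finding an eigenvalue from a quasimode and a resolvent bound on a circle. The reduced equation is a relative of the near-inertial wave equation of \cite{YBJ}. In the ball we use the invariant polynomial subspaces of the inviscid problem \cite{IJW,BR}.

The paper is organized as follows. Section \ref{s2} contains the estimates valid in a general container and the proof of Theorem \ref{thm:gen}. Theorem \ref{thm:ball} is proved in Section \ref{s3} and Theorem \ref{thm:cyl} in Section \ref{s4}. These last two sections are independent, and each has its own notation.

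\section{Properties of the operator in a general container}\label{s2}
\subsection{Circular components}
Set $u_\pm=(u_1\pm iu_2)/\sqrt2$ and $\partial_\pm=(\partial_1\pm i\partial_2)/\sqrt2$. We list vectors in the unitary coordinates $(u_+,u_-,u_3)$, and write $x=(x_h,z)$. Then
\[
e_3\times u=(iu_+,-iu_-,0)\,,\quad\nabla p=(\partial_+p,\partial_-p,\partial_3p)\,,\quad \Div u=\partial_-u_++\partial_+u_-+\partial_3u_3\,.
\]
Moreover $2\partial_+\partial_-=\Delta_h$, and the formal adjoint of $\partial_+$ is $-\partial_-$. For $\lambda\in\R$ we put $\mu=1-\lambda$, so that $\sg_{i\lambda}(u,w)=\ep^2\la\nabla u,\nabla w\ra+i\qg(u,w)$ with
\[
\qg(u,w)=\mu\la u_+,w_+\ra-(1+\lambda)\la u_-,w_-\ra-\lambda\la u_3,w_3\ra\,.
\]
In particular,
\begin{equation}\label{eq:q}
\qg(u,u)=\mu\|u\|^2-2\|u_-\|^2-\|u_3\|^2\,.
\end{equation}
A horizontal field $\Psi=(\Psi_+,\Psi_-)$ generates the divergence free field
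\[
\Dg\Psi=(\partial_3\Psi_+,\,\partial_3\Psi_-,\,-\partial_-\Psi_+-\partial_+\Psi_-)\,.
\]

Let $\Sigma=\{x\in\Omega:d(x,\partial\Omega)<\ep\}$. By a \emph{cutoff} we mean a smooth function $\chi$ with values in $[0,1]$, which vanishes near a specified part of the boundary, equals $1$ at distance at least $\ep$ from that part, and satisfies $|\nabla^j\chi|\le C\ep^{-j}$ for $j=1,2$. Hardy's inequality gives $\|u\|_{L^2(\Sigma)}\le C\ep\|\nabla u\|$ for $u\in\Vg$. Hence, if $Z\in H^1(\Omega)$ vanishes outside $\Sigma$ and $|\Lambda|\le2$,
\begin{equation}\label{eq:layer}
|\sg_\Lambda(u,Z)|+|\sg_\Lambda(Z,u)|\le C\ep\|\nabla u\|\,\|Z\|_\ep\,,\qquad\|Z\|_\ep:=\|Z\|+\ep\|\nabla Z\|\,.
\end{equation}

\subsection{Localization of the frequency}
We call $(u,\lambda)\in D(S_\ep)\times[0,\infty)$ a \emph{$K$-pair} if $\|u\|=1$ and $f=(S_\ep-i\lambda)u$ satisfies $\|f\|\le\ep^2K^2$. By conjugation, the restriction $\lambda\ge0$ is harmless. The real and imaginary parts of $\la f,u\ra$ give
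\begin{equation}\label{eq:pair}
\|\nabla u\|\le K\,,\qquad|\qg(u,u)|\le\ep^2K^2\,.
\end{equation}
The following auxiliary lemma uses the classical link between the helicity of inertial waves and the direction in which they carry energy \cite{Mo}.
\begin{lemma}\label{lem:mu}
If $1\le K\le1/\ep$, every $K$-pair satisfies $|\mu|\le C\ep K^2$.
\end{lemma}
\begin{proof}
By \eqref{eq:q} and \eqref{eq:pair} we have $\mu\ge-\ep^2K^2$, so we may assume $0\le\lambda\le1$. By interior regularity $\zeta=\curl u\in H^1_{loc}$, and
\[
-\ep^2\Delta\zeta-\partial_3u-i\lambda\zeta=\curl f\,.
\]
Let $\chi$ be a cutoff for $\partial\Omega$. Testing with $\chi^2\zeta$ and using $\|f\|\le\ep K$, we get from the real part
\[
\ep^2\|\nabla(\chi\zeta)\|^2\le CK^2+C\ep K\|\nabla(\chi\zeta)\|\,.
\]
Hence $\ep\|\chi\nabla\zeta\|\le CK$. We next test with $\phi u$, where $\phi=z\chi^2$. By Hardy's inequality the viscous term and the source term are $O(\ep K^2)$. As $2i\Im(\zeta\cdot\bar u)=\Div(u\times\bar u)$, the real part gives
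\[
\int_\Omega\nabla\phi\cdot\big(|u|^2e_3+i\lambda\,u\times\bar u\big)\,dx\le C\ep K^2\,.
\]
The contribution of $\Sigma$ is $O(\ep K^2)$. Outside $\Sigma$ the integrand is $|u|^2-\lambda(|u_+|^2-|u_-|^2)\ge\mu|u|^2$. Since $\|u\|_{L^2(\Sigma)}^2\le C\ep^2K^2$, the lemma follows.
\end{proof}

\subsection{Heuristics}
This subsection only motivates the proofs. For small $\mu$, \eqref{eq:q} forces $u$ to point along $(1,0,0)$, which spans the kernel of $e_3\times{}-\,i$. Eliminating $u_-$, $u_3$ and $p$ suggests
\[
(-\ep^2\partial_3^2+i\mu)\partial_3^2u_+-\tfrac i2\Delta_hu_+=0\,,
\]
with the Dirichlet condition on each horizontal slice. If $\kappa$ is an eigenvalue of a slice, a wave with vertical wave number $k$ has $\mu\approx\kappa/(2k^2)$. It moves vertically at speed $\kappa k^{-3}$ and is damped at the rate $\ep^2k^2$. For $k\approx\ep^{-2/5}$ it survives for a time $\ep^{-6/5}$ before it reaches the top or the bottom. In a cylinder it is then reflected. The lids add $2\ep\sqrt\kappa/k$ to the damping rate, and the sum of the two rates has minimum $3(\kappa\ep^4)^{1/3}$.

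\subsection{Proof of Theorem \ref{thm:gen}}
By Sard's theorem there is an open interval $I$ over which some component of $\Omega\cap\{z\in I\}$ is a smooth family of smooth planar domains. Let $k(z)^2$ and $w(\cdot,z)$ be the first Dirichlet eigenvalue and the positive normalized eigenfunction of the slice at height $z$. As the eigenvalue is simple, $k$ and $w$ are smooth, the latter up to the boundary. Fix $0\ne\alpha\in C_0^\infty(I)$ and $\Phi$ with $\Phi'=k$. Set $\theta=\ep^{2/5}$, $\mu=\theta^2/2$, and
\[
G=\theta e^{i\Phi/\theta}\alpha w\,,\qquad U=\Dg(G,0)\,,\qquad p=\theta^2e^{i\Phi/\theta}\frac{\alpha}{ik}\,\partial_-w\,,
\]
all extended by zero to the rest of $\Omega$. Since $\partial_+\partial_-w=-k^2w/2$, we have uniformly
\[
(\mu U_+,0,-\lambda U_3)-\nabla p=\big(O(\theta^3),O(\theta^2),O(\theta^2)\big)\,.
\]
Let $\chi$ be a cutoff for $\partial\Omega$ and $W=\Dg(\chi G,0)\in\Vg$. In $\Sigma$ we have $|G|\le C\theta\ep$, $|\nabla G|\le C\theta$ and $|\nabla^2G|\le C$. Hence $\|U-W\|_\ep\le C\theta\ep^{1/2}$ and $c\le\|W\|\le C$. Using \eqref{eq:layer}, $\|\nabla U\|\le C/\theta$ and $\la\nabla p,u\ra=0$, we obtain for all $u\in\Vg$
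\begin{equation}\label{eq:qm1}
|\sg_{i\lambda}(W,u)|\le C\big(\theta^3\|u\|+\theta^2\|u_-\|+\theta^2\|u_3\|+\theta^4\|\nabla u\|\big)\,.
\end{equation}
Take $u=(S_\ep^*+i\lambda)^{-1}W$. The left-hand side is then $\|W\|^2$, and $|\sg_{i\lambda}(u,u)|\le C\|u\|$. By \eqref{eq:q},
\[
\theta^5\|\nabla u\|^2\le C\|u\|\,,\qquad\|u_-\|^2+\|u_3\|^2\le\theta^2\|u\|^2+C\|u\|\,.
\]
Thus \eqref{eq:qm1} gives $c\le\theta^3\|u\|+(\theta^3\|u\|)^{1/2}$. Consequently $R_\ep\ge c\theta^{-3}$, and \eqref{eq:TR} completes the proof.\qed

\section{The ball}\label{s3}
\subsection{Problem setting}
Let $\Omega$ be the unit ball. We extend fields by zero and denote by $\hat u(\rho\omega)$, $\rho>0$, $\omega\in S^2$, the unitary Fourier transform. Let $j_n$ be the spherical Bessel functions and $\nu_n=2n+3$. We use the classical formulas
\begin{gather}
\int_0^1r^{l+2}P_k^{(0,l+1/2)}(2r^2-1)j_l(\rho r)\,dr=(-1)^k\frac{j_{l+2k+1}(\rho)}\rho\,,\label{eq:zern}\\
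\int_0^\infty j_{n+1}j_{n'+1}\,d\rho=\frac{\pi\delta_{nn'}}{2\nu_n}\ \ (n-n'\text{ even})\,,\qquad\nu_{n+1}\frac{j_{n+2}}\rho=j_{n+1}+j_{n+3}\,,\label{eq:bes}
\end{gather}
where $P_k^{(a,b)}$ are the Jacobi polynomials. Let $\Pi_n\subset L^2(S^2,\C^3)$ be the space of tangent fields whose Cartesian components are restrictions of homogeneous polynomials of degree $n$.

\begin{lemma}\label{lem:model}
Every divergence free $u\in L^2(\R^3,\C^3)$ supported in $\overline\Omega$ has a unique expansion
\begin{equation}\label{eq:exp}
\hat u=\sqrt{2/\pi}\sum_ni^n\nu_n\frac{j_{n+1}(\rho)}\rho\,y_n(\omega)\,,\quad y_n\in\Pi_n\,,\quad\|u\|^2=\sum_n\nu_n\|y_n\|^2\,.
\end{equation}
If $u\in\Vg$, there exist $s_n\in\Pi_n$, with $s_n=0$ for $n\le0$, such that
\begin{equation}\label{eq:s}
\nu_ny_n=s_n-s_{n-2}\,,\qquad\|\nabla u\|^2=\sum_n\nu_{n+1}\|s_n\|^2\,.
\end{equation}
Conversely, every finite sequence $s_n\in\Pi_n$ arises in this way from some $u\in\Vg$.
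\end{lemma}
\begin{proof}
The functions $r^lP_k^{(0,l+1/2)}(2r^2-1)Y_{lm}$, with $Y_{lm}$ the spherical harmonics, form an orthogonal basis of $L^2(\Omega)$. Grouping them by $n=l+2k$ and using \eqref{eq:zern} gives \eqref{eq:exp} with $y_n$ homogeneous of degree $n$. The terms are orthogonal, by \eqref{eq:bes} or by parity in $\omega$. For the same reason $\omega\cdot\hat u=0$ if and only if all the $y_n$ are tangent.

Let $u\in\Vg$. Applying \eqref{eq:exp} to $\curl u$, and using $\rho\hat u=i\omega\times\widehat{\curl u}$, we get
\[
\hat u=\sqrt{2/\pi}\sum_ni^n\nu_{n+1}\rho^{-2}j_{n+2}(\rho)\,s_n(\omega)\,,
\]
where $s_n$ is tangent and has parity $(-1)^n$. Now \eqref{eq:bes} yields \eqref{eq:s}, and $s_n\in\Pi_n$ follows by induction. Conversely, a finite sum of this form is of the type \eqref{eq:exp} and satisfies $\rho\hat u\in L^2$, so that $u\in\Vg$.
\end{proof}

The tangent fields of a given parity have an orthogonal basis containing, for each $l\ge1$ and $|m|\le l$, exactly one of $\omega\times\nabla Y_{lm}$ and $\nabla Y_{lm}$. The components of these two fields have degree $l$ and $l+1$ respectively. By rotation invariance, $\Pi_n$ is spanned by the basis elements of parity $(-1)^n$ with $l\le n$.

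In spherical coordinates $(\vartheta,\phi)$, the map $y\mapsto y_\vartheta+iy_\phi$ is an isometry on the fields of a given parity, because the antipodal map exchanges $|y_\vartheta\pm iy_\phi|$. It sends the tangential part of $e_3\times y$, namely $\omega_3\,\omega\times y$, to $it(y_\vartheta+iy_\phi)$, where $t=\cos\vartheta$. It sends the above basis to the spherical harmonics of spin one.

The problem therefore splits into orthogonal \emph{sectors}, labelled by $m$ and by the parity of $n$. The indices $n$ of that parity are called \emph{rows}. Each sector is described in $L^2(-1,1)$ by the normalized Wigner functions $d^l_{m1}$, $l\ge l_0:=\max(1,|m|)$. We recall from \cite[Chapter 4]{VMK} that they are eigenfunctions of
\[
\mathcal L=-\partial_t(1-t^2)\partial_t+\frac{m^2-2mt+1}{1-t^2}
\]
with eigenvalues $l(l+1)$, and that in this basis multiplication by $t$ is the Jacobi matrix
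\begin{gather*}
(Jy)(l)=a_{l+1}y(l+1)+b_ly(l)+a_ly(l-1)\,,\\
a_l=\frac1l\sqrt{\frac{(l^2-m^2)(l^2-1)}{4l^2-1}}\,,\qquad b_l=\frac m{l(l+1)}\,.
\end{gather*}
We identify functions with their sequences of coefficients. Let $P_n$ be the projection on the indices $l\le n$, whose range we still call $\Pi_n$.

Let $(S_\ep-i\lambda)u=f$, and let $g_n$ be the coefficients of $-if$ in \eqref{eq:exp}. Testing with the fields that have a single nonzero $s_n$, we obtain in each sector
\begin{equation}\label{eq:rows}
P_n(J-\lambda)y_n=q_n+g_n\,,\qquad q_n-P_nq_{n+2}=i\ep^2\nu_{n+1}s_n\,,
\end{equation}
where the first equality defines $q_n\in\Pi_n$.

\subsection{Properties of the Jacobi matrix}
For $y\in\Pi_n$ set $\Xi(y)=\|\sqrt{1-t^2}\,y\|$. The quadratic form of $\mathcal L$ gives
\begin{equation}\label{eq:bern}
\Xi(y')^2+(|m|-1)^2\|(1-t^2)^{-1/2}y\|^2\le(n+1)^2\|y\|^2\,.
\end{equation}
An integration by parts yields
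\[
2\|y\|^2=3\Xi(y)^2+2\Re\int_{-1}^1t(1-t^2)y'\bar y\,dt\le Cn\,\Xi(y)\|y\|\,.
\]
For $|m|\ge2$ we also use $\|y\|^2\le\Xi(y)\|(1-t^2)^{-1/2}y\|$. Since $1-t\ge(1-t^2)/2$, we conclude that
\begin{equation}\label{eq:unc}
\la(1-J)y,y\ra\ge c\,l_0^2n^{-2}\|y\|^2\,,\qquad y\in\Pi_n\,.
\end{equation}

Fix $\beta\in(0,1)$, on which the constants in this subsection may depend, and let $\lambda=1-\theta^2$ with $\theta>0$ small. For $l\ge\beta l_0/(2\theta)$ we have
\[
|2a_l-1|+|b_l|\le3l_0^2/l^2\le C\theta^2\,.
\]
For such $l$, the equation $(J-\lambda)y=r$ implies
\begin{equation}\label{eq:rec}
|y(l+1)-2y(l)+y(l-1)|\le2|r(l)|+C\theta^2\max_{|l'-l|\le1}|y(l')|\,.
\end{equation}
Set $M_l(y)=|y(l)|+\theta^{-1}|y(l+1)-y(l)|$. We begin with an inequality of Rellich type.

\begin{lemma}\label{lem:rel}
Let $n\ge\beta l_0/(2\theta)$, let $y$ be any sequence, and let $r=P_n(J-\lambda)y$. Then
\[
\|P_ny\|\le C\big(n^{1/2}M_n(y)+n\theta^{-1}\|r\|\big)\,.
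\]
\end{lemma}
\begin{proof}
Redefine $y(l)$ for $l>n+1$ so that $(J-\lambda)y=r$ everywhere. By \eqref{eq:rec}, $M_{l+1}\le(1+C\theta)M_l$ for $l\ge n$. Let $v(l)=\psi(\theta(l-n-1))y(l)$, where $\psi$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Then $(J-\lambda)v=r+\tilde r$, where $\tilde r$ is supported on $O(1/\theta)$ indices in $(n,Cn]$ and $|\tilde r|\le C\theta^2M_n$.

The skew-symmetric operator $A=\frac12[t,\mathcal L]=(1-t^2)\partial_t-t$ satisfies $[A,J]=1-J^2$ and
\[
(Av)(l)=(l+1)a_{l+1}v(l+1)-la_lv(l-1)\,.
\]
As $n\theta\ge\beta/2$, we have $|Av|\le Cn\theta M_n$ on the support of $\tilde r$. By \eqref{eq:bern} applied to $r$,
\[
|\la r,Av\ra|=|\la Ar,v\ra|\le(n+1)\|r\|\,\Xi(v)+\|r\|\|v\|\,.
\]
The identity $\Xi(v)^2=-2\Re\la r+\tilde r,Av\ra$ now gives
\[
\Xi(v)^2\le C\big(n^2\|r\|^2+\|r\|\|v\|+n\theta^2M_n^2\big)\,.
\]
On the other hand,
\[
\Xi(v)^2=\|v\|^2-\|\lambda v+r+\tilde r\|^2\ge\tfrac12\theta^2\|v\|^2-C\theta^{-2}\|r+\tilde r\|^2\,.
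\]
Since $\|\tilde r\|^2\le C\theta^3M_n^2$ and $\theta^{-1}\le Cn$, the lemma follows.
\end{proof}

A \emph{block} is a pair of integers $(N,\ell)$ with $N\ge\beta l_0/\theta$ and $10\le\ell\le c_1/\theta$. Here $c_1\le\beta/20$ is fixed in the next lemma, so that $\ell\le N/20$. To a block we attach the intervals
\[
I=[N,N+\ell)\,,\qquad I'=[N-\ell,N+2\ell]\,,\qquad\Ig=[N-2\ell,N+4\ell]\,.
\]
Let $p$ be the real solution of $(J-\lambda)p=0$ on $l\ge l_0$ with $p(l_0)>0$ and $\|P_{N-\ell}p\|=1$. Let $n_0$ be a row in $I'$ minimizing $|p(n+1)|$. For a sequence $\zeta$ we write $\zeta^*=\max_\Ig|\zeta|$.

\begin{lemma}\label{lem:loc}
For sufficiently small $c_1$ the following holds. If $(J-\lambda)\zeta=0$ on $\Ig$, then $|\zeta(l+1)-\zeta(l)|\le C\zeta^*/\ell$ on $\Ig$. The sum of $|\zeta|^2$ over the indices of a given parity, in any subinterval of $\Ig$ of length $\ell$, is at least $c\ell\zeta^{*2}$. Furthermore, for all rows $n\in I'$,
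\begin{equation}\label{eq:p}
\|P_np\|\le C\,,\qquad p^*\ge c\,\theta\ell N^{-1/2}\,,\qquad|p(n+1)|\ge c\,p^*|n-n_0|/\ell\,.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:rec}, the first difference of $\zeta$ varies by at most $Cc_1^2\zeta^*/\ell$ on $\Ig$. Hence $\zeta$ is within $Cc_1^2\zeta^*$ of an affine function, and the first two assertions follow. The second, applied to $p$ on $[N-2\ell,N-\ell]$, gives $\ell p^{*2}\le C$, whence $\|P_np\|\le C$. Lemma \ref{lem:rel} gives $1\le CN^{1/2}p^*/(\theta\ell)$.

If the first difference of $p$ is somewhere smaller than $p^*/(40\ell)$ in modulus, then $|p|\ge p^*/2$ on $\Ig$. Otherwise $p$ is monotone on $\Ig$, and
\[
2|p(n+1)|\ge|p(n+1)-p(n_0+1)|\ge p^*|n-n_0|/(40\ell)\,.\qedhere
\]
\end{proof}

\subsection{Preliminary inequalities}\label{ss:prel}
In the rest of this section we consider a sequence of $K$-pairs such that
\begin{equation}\label{eq:eta}
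\ep\to0\,,\qquad K\to\infty\,,\qquad\eta:=\ep^2K^5\to0\,,
\end{equation}
and we derive a contradiction. By Lemma \ref{lem:mu}, $\mu\to0$. We call $\nu_n\|y_n\|^2$ the \emph{mass} of the row $n$. The total mass, over all sectors, is $1$.

By \eqref{eq:s}, the rows $n\ge N$ have total mass at most $CK^2/N^2$. We fix $C_0$ so that the rows $n>C_0K$ have mass at most $1/4$. By \eqref{eq:pair}, summing over all rows and sectors,
\[
\sum\nu_n\la(1-J)y_n,y_n\ra=\mu-\qg(u,u)\le\mu+\ep^2K^2\,.
\]
Hence \eqref{eq:unc} gives $\mu+\ep^2K^2\ge cK^{-2}$. As $\ep^2K^4\to0$, we may set $\theta=\sqrt\mu$, and
\begin{equation}\label{eq:thK}
\theta K\ge c\,,\qquad\ep^2K^2\le\theta^2\,.
\end{equation}
Using \eqref{eq:unc} again, we fix $\beta$ so that the rows $n<\beta l_0/\theta$ have total mass at most $1/4$. The other rows are called \emph{regular}.

Let $N_*=\ep^{-1/2}$, so that $N_*/K\to\infty$. In each sector set $\tau(l)=\max_{n\le N_*}|q_n(l)|$ and
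\[
D=\sum_n\nu_{n+1}\|s_n\|^2\,,\qquad F=\sum_n\nu_n\|g_n\|^2\,,\qquad Q=\sum_l\tau(l)^2\,.
\]
A subscript $\Ig$ restricts these sums to $\Ig$.

Suppose that $\Ig\subset[N/2,3N]$ has length at most $6\ell$, where $10\le\ell\le N$. A \emph{weight} is a sequence $\varphi$ on the rows such that $|\varphi_{n+2}-\varphi_n|\le C/\ell$, and $\varphi_n=0$ unless $n$ and $n-2$ lie in $\Ig$. By \eqref{eq:s} and a summation by parts,
\begin{equation}\label{eq:avg}
\Big\|\sum_n\varphi_ny_n\Big\|\le\frac C{N\ell}\sum_{n\in\Ig}\|s_n\|\le C\Big(\frac{D_\Ig}{N^3\ell}\Big)^{1/2}\,.
\end{equation}

\begin{lemma}\label{lem:tau}
The sums of $D$, $F$ and $Q$ over all sectors are at most $K^2$, $\ep^4K^4$ and $C\ep^3K^2$ respectively.
\end{lemma}
\begin{proof}
Only $Q$ needs an argument. For $l\le n\le N_*\le n'\le2N_*$, \eqref{eq:rows} gives
\[
|q_n(l)-q_{n'}(l)|\le\ep^2\sum_{j\le2N_*}\nu_{j+1}|s_j(l)|\,.
\]
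The right-hand side has $\ell^2$ norm at most $C\ep^2N_*D^{1/2}$. We now average $q_{n'}(l)=((J-\lambda)y_{n'})(l)-g_{n'}(l)$ over $n'$, with a nonnegative weight on $[N_*,2N_*]$ of sum $N_*$. By \eqref{eq:avg} the average has norm at most $C(N_*^{-3}D^{1/2}+N_*^{-1}F^{1/2})$. Thus $Q\le C(\ep^3D+\ep F)$.
\end{proof}

Let $L\ge10C_0^3$ be a large constant, to be chosen last, and set
\[
N_1=(2L/c_1)^{1/3}K\theta^{1/3}\,.
\]
Constants that depend on $L$ are written $C_L$.

\subsection{The case $n\ge N_1$}
\begin{proposition}\label{prop:block}
For every block with $N\le C_0K$,
\[
\sum_{n\in I}\nu_n\|y_n\|^2\le C\log^2\ell\,\Big[\Big(\frac1{N^2\ell}+\frac{\ep^4N^4\ell}{\theta^4}\Big)D_\Ig+\frac{N^2}{\theta^4}F_\Ig+\frac{N^2\ell^3}{\theta^2}Q_\Ig\Big]\,.
\]
\end{proposition}
\begin{proof}
Set
\begin{gather*}
X=\Big(\frac{D_\Ig}{N^3\ell}\Big)^{1/2},\qquad\mathcal R=\ep^2(N\ell D_\Ig)^{1/2}+\Big(\frac{F_\Ig}N\Big)^{1/2},\\
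Y=\frac{N\mathcal R}{\theta^2}+\frac{(N\ell^3Q_\Ig)^{1/2}}\theta\,.
\end{gather*}
We have to bound $\sum_I\|y_n\|^2$ by $C\log^2\ell\,(X+Y)^2$.

\paragraph{Decomposition of the rows.}
Let $y^\flat=\ell^{-1}\sum\varphi_ny_n$, where $\varphi\ge0$ is a weight of sum $\ell$ supported in $[N+3\ell,N+4\ell]$. By \eqref{eq:avg}, $\|y^\flat\|\le CX/\ell$. For a row $n\in I'$, \eqref{eq:rows} shows that $r=P_n(J-\lambda)(y_n-y^\flat)$ satisfies $\|r\|\le C\mathcal R$.

Since $p$ is real and has no two consecutive zeros, we can choose $\alpha_n\in\C$ so that
\[
v_n=y_n-y^\flat-\alpha_np\quad\text{satisfies}\quad v_n(n+1)=(1+i\theta)v_n(n)\,.
\]
Then $\Im\la r,P_nv_n\ra=a_{n+1}\theta|v_n(n)|^2$, so that $M_n(v_n)^2\le C\theta^{-1}\mathcal R\|P_nv_n\|$. By Lemma \ref{lem:rel},
\begin{equation}\label{eq:v}
\|P_nv_n\|\le CN\mathcal R/\theta\le C\theta Y\,,\qquad|v_n(n+1)|\le CN^{1/2}\mathcal R/\theta\,.
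\end{equation}
Apply $P_{N-\ell}$ to the definition of $v_n$, and use \eqref{eq:avg} and $\theta\ell\le1$. For every weight $\varphi$ supported in $I'$ we obtain
\begin{equation}\label{eq:al}
\Big|\sum_n\varphi_n\alpha_n\Big|\le C(X+Y)\,.
\end{equation}

\paragraph{The boundary condition.}
On $[N-2\ell,N+3\ell]$ the sequence $(J-\lambda)y^\flat$ has norm at most $Q_\Ig^{1/2}+C\mathcal R$. Let $\zeta$ solve $(J-\lambda)\zeta=0$ on $\Ig$ and agree with $-y^\flat$ at the first two points of $\Ig$. Summing \eqref{eq:rec} twice gives
\[
|y^\flat+\zeta|\le C\ell^{3/2}(Q_\Ig^{1/2}+\mathcal R)\quad\text{on }[N-2\ell,N+3\ell]\,.
\]
Now $y_n(n+1)=0$ and $\ell^{3/2}\le N^{1/2}/\theta$. By \eqref{eq:v} and \eqref{eq:p} it follows that
\begin{equation}\label{eq:bc}
|\alpha_np(n+1)-\zeta(n+1)|\le C\theta N^{-1/2}Y\le Cp^*Y/\ell\,.
\end{equation}

\paragraph{Estimation of $\alpha_n$.}
Let $\psi$ be a weight supported in $I'$, with $0\le\psi\le1$ and $\psi=1$ on $I$. If $\zeta\neq0$, Lemma \ref{lem:loc} shows that
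\[
\varphi_n=\psi_n\,p(n+1)\overline{\zeta(n+1)}/(p^*\zeta^*)
\]
is a weight. Inserting it in \eqref{eq:al}, and using \eqref{eq:bc} and Lemma \ref{lem:loc}, we get $\ell\zeta^*/p^*\le C(X+Y)$. Hence, by \eqref{eq:bc} and \eqref{eq:p},
\[
|\alpha_n|\le C(X+Y)/|n-n_0|\qquad(n\in I',\ n\ne n_0)\,.
\]
If $n_0\in I$, then \eqref{eq:al} with $\varphi=\psi$ gives $|\alpha_{n_0}|\le C\log\ell\,(X+Y)$. We conclude by summing the squares of $\|y_n\|\le C(|\alpha_n|+X/\ell+\theta Y)$ over $I$.
\end{proof}

\begin{lemma}\label{lem:high}
The regular rows in $[N_1,C_0K]$ have total mass at most $CL^{-2/3}+o(1)$.
\end{lemma}
\begin{proof}
In each sector we cover these rows by consecutive intervals $I$, taking $\ell=\lceil L(K/N)^3\rceil$. The choice of $L$ and $N_1$ ensures that $10\le\ell\le c_1/\theta$. Since $\ell\le N/20$, the intervals $\Ig$ have overlap bounded by an absolute constant. By Proposition \ref{prop:block} and Lemma \ref{lem:tau}, it remains to bound four coefficients uniformly in the block.

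First, $(K/N)^2\le(\ell/L)^{2/3}$ gives
\[
\log^2\ell\,\frac{K^2}{N^2\ell}\le CL^{-2/3}\,.
\]
Next, by \eqref{eq:thK},
\[
\log^2\ell\,\Big(\frac{\ep^4N^4\ell K^2}{\theta^4}+\frac{\ep^4K^4N^2}{\theta^4}\Big)\le C_L\eta^2\,\frac NK\log^2\ell\le C_L\eta^2\,.
\]
Finally, $N\ge\beta/\theta$ implies $\ell\le C_L(K\theta)^3$. Together with $\ell\le1/\theta$ this gives
\[
\ell^{7/3}=\ell^{13/12}\ell^{5/4}\le C_LK^{13/4}\theta^2\,.
\]
As $N^2\le C_LK^2\ell^{-2/3}$, we obtain
\[
\log^2\ell\,\frac{\ep^3K^2N^2\ell^3}{\theta^2}\le C_L\ep^3K^{29/4}\log^2K=C_L\eta^{3/2}K^{-1/4}\log^2K\to0\,.\qedhere
\]
\end{proof}

\subsection{The case $n<N_1$}
\begin{lemma}\label{lem:low}
The regular rows $n<N_1$ have total mass $o(1)$.
\end{lemma}
\begin{proof}
We may assume that such rows exist. Then $\theta N_1\ge\beta$, and hence $\theta^{-1}\le C_LK^{3/4}$. We cover them by at most $C\theta N_1$ consecutive intervals $I$, with $\ell=\lfloor c_1/\theta\rfloor$. Set $r_n=q_n+g_n$ and $B_n=\nu_na_{n+1}y_n(n)$. With $\delta_l$ the canonical basis,
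\begin{equation}\label{eq:B}
\nu_n(J-\lambda)y_n=\nu_nr_n+B_n\delta_{n+1}\,.
\end{equation}
Pairing with $p$ gives $B_np(n+1)=-\nu_n\la r_n,p\ra$. By \eqref{eq:p},
\begin{equation}\label{eq:B1}
\sum_{n\in I',\,n\ne n_0}|B_n|\le\frac{CN^{3/2}}\theta\Big(Q^{1/2}\log\ell+(F_\Ig/N)^{1/2}\Big)\,.
\end{equation}

To treat $n_0$, choose a row $N_2\in[2N_1,3N_1]$ such that $\|s_{N_2}\|^2\le CD/N_1^2$. Summing \eqref{eq:B} over $n\le N_2$ gives
\[
(J-\lambda)s_{N_2}=\sum_{n\le N_2}B_n\delta_{n+1}+h\,,\qquad\|h\|^2\le C(N_1^4Q+N_1^2F)\,.
\]
We pair this with a smooth bump $\psi$ at scale $\ell$, with $0\le\psi\le1$, equal to $1$ on $I+1$ and supported in $I'+1$. It satisfies $\|\psi\|\le C\theta^{-1/2}$ and $\|(J-\lambda)\psi\|\le C\theta^{3/2}$. Therefore, if $n_0\in I$,
\[
|B_{n_0}|\le\sum_{n\in I',\,n\ne n_0}|B_n|+C\theta^{3/2}\|s_{N_2}\|_{\ell^2(\Ig)}+C\theta^{-1/2}\|h\|_{\ell^2(\Ig)}\,.
\]

Since $y_n(n+1)=0$, Lemma \ref{lem:rel} gives $\nu_n\|y_n\|^2\le C\theta^{-2}(|B_n|^2+n^3\|r_n\|^2)$. We sum over the blocks, using \eqref{eq:B1} and the last display. In each sector the mass in question is at most
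\[
C\big(\theta^{-3}N_1^4Q\log^2\ell+\theta^{-4}N_1^2F+\theta N_1^{-2}D\big)\,.
\]
By Lemma \ref{lem:tau}, the sum over all sectors is at most
\[
C_L\big(\theta^{-5/3}\ep^3K^6\log^2K+\eta^2+\theta^{1/3}\big)\,.
\]
This tends to zero, because $\theta^{-5/3}\ep^3K^6\le C_L\eta^{3/2}K^{-1/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ball}}
The lower bound is Theorem \ref{thm:gen}. If the upper bound fails, then by \eqref{eq:TR} $\ep^{6/5}R_\ep\to\infty$ along a sequence $\ep\to0$. There are then $K$-pairs with $K=\max(2\ep^{-1}R_\ep^{-1/2},\ep^{-1/3})$, and these satisfy \eqref{eq:eta}. Adding the masses found in Subsection \ref{ss:prel} and in Lemmas \ref{lem:high} and \ref{lem:low}, we get
\[
1\le\tfrac12+CL^{-2/3}+o(1)\,.
\]
This is false for sufficiently large $L$.\qed

\section{Finite cylinders}\label{s4}
\subsection{The problem}
Let $\Omega=\mathcal O\times(0,1)$ and $\Gamma=\partial\mathcal O\times(0,1)$. Let $\kappa_1<\kappa_2\le\cdots$ be the eigenvalues of the Dirichlet Laplacian $-\Delta_D$ in $\mathcal O$, with real orthonormal eigenfunctions $w_j$. Throughout this section
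\[
K=\ep^{-1/3}\,,\qquad\varrho_j=3\kappa_j^{1/3}\,.
\]
In the next two subsections we consider, for $\ep\to0$, a sequence $(u,\lambda)$ such that
\begin{equation}\label{eq:seq}
\lambda\ge0\,,\qquad\|u\|=1\,,\qquad\|(S_\ep-i\lambda)u\|\le CK^{-4}\,.
\end{equation}
By \eqref{eq:q}, \eqref{eq:pair} and Lemma \ref{lem:mu},
\begin{equation}\label{eq:ap}
\|\nabla u\|\le CK\,,\qquad|\mu|\le C/K\,,\qquad\|u_-\|^2+\|u_3\|^2\le\mu+CK^{-4}\,.
\end{equation}

\subsection{Elimination of two components}
Let $\mathcal G$ be the space of $G\in H^2\cap H^1_0(\Omega)$ such that $\partial_3G\in H^1_0(\Omega)$. Let $\Sigma'$ be the layer of width $\ep$ along $\Gamma$.
\begin{lemma}\label{lem:test}
For $G\in\mathcal G$ and $W=\Dg(G,0)$,
\[
|\sg_{i\lambda}(u,W)|\le C\big(K^{-4}\|W\|+K^{-7/2}\|W_3\|_{L^2(\Gamma)}+K^{-5}\|\nabla^2G\|_{L^2(\Sigma')}\big)\,.
\]
\end{lemma}
\begin{proof}
Let $\chi(x_h)$ be a cutoff for $\Gamma$ and $Z=\Dg((1-\chi)G,0)$. Then $W-Z\in\Vg$. On $\Gamma$ we have $G=0$, and hence $|\nabla G|=\sqrt2|W_3|$. Integration along the normals gives
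\[
\|Z\|_\ep\le C\big(\ep^{1/2}\|W_3\|_{L^2(\Gamma)}+\ep\|\nabla^2G\|_{L^2(\Sigma')}\big)\,.
\]
We now test the equation with $W-Z$ and use \eqref{eq:layer}.
\end{proof}

From now on $G=-2\Delta_D^{-1}\partial_+u_3$, the inverse being taken on each slice. The operator $\mathcal B=2\Delta_D^{-1}\partial_+^2$ is bounded on $H^1_0(\mathcal O)$. It extends boundedly to $L^2(\mathcal O)$, since its adjoint is $2\partial_-^2\Delta_D^{-1}$. From $\Div u=0$ we get
\begin{equation}\label{eq:G}
\partial_3G=u_++\mathcal Bu_-\,.
\end{equation}
Consequently $G\in\mathcal G$, $\|G\|_{H^2}\le CK$, and $\|\nabla_hG\|\le C\|u_3\|$.

\begin{lemma}\label{lem:elim}
We have $\mu\ge cK^{-2}$ and $\|u_-\|\le C\mu$.
\end{lemma}
\begin{proof}
By \eqref{eq:ap} and \eqref{eq:G}, $\|\partial_3G\|\to1$. Since $\|\partial_3G\|^2\le\|G\|\|\partial_3^2G\|\le CK\|u_3\|$, the first claim follows from \eqref{eq:ap}.

Let $W=\Dg(G,0)$ and $h=u_3-W_3$. As $\partial_+h=0$, we have $\la h,W_3\ra=0$. Hence
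\[
\qg(u,W-u)=\mu\la u_+,\mathcal Bu_-\ra+(1+\lambda)\|u_-\|^2+\lambda\|h\|^2\,.
\]
On $\Gamma$ we have $W_3=-h$, so that $\|W_3\|_{L^2(\Gamma)}^2\le CK\|h\|$. Lemma \ref{lem:test} and \eqref{eq:pair} now give
\[
\|u_-\|^2+\|h\|^2\le C\big(\mu\|u_-\|+K^{-4}+K^{-3}\|h\|^{1/2}\big)\,.
\]
By Young's inequality, $\|u_-\|\le C(\mu+K^{-2})$.
\end{proof}

\begin{lemma}\label{lem:mu2}
We have $\mu\le CK^{-3/2}$.
\end{lemma}
\begin{proof}
Extend $u$ to a field of period $2$ in $z$, with $u_\pm$ even and $u_3$ odd. Let $\mathsf M$ be the convolution in $z$ with an even mollifier of width $\delta=bK^{-2}$, where $b>0$ is fixed below. Set $U=\mathsf Mu$. Since $u$ vanishes on the lids, $\|U(\cdot,j)\|^2\le C\delta K^2$ for $j=0,1$.

Let $\phi$ have period $1$, with $\phi=z-1/2$ on $(0,1)$. The field $\Psi=\mathsf M(\phi U_+,\phi U_-)$ is odd about each lid and vanishes on $\Gamma$. Moreover,
\[
W:=\Dg\Psi=\mathsf M\big(\partial_3(\phi U_+),\,\partial_3(\phi U_-),\,\phi\,\partial_3U_3\big)\,.
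\]
Taking the jumps of $\phi$ into account, we find $\|W\|\le CK$ and $\|\nabla W\|\le CK/\delta$. Let $\chi(z)$ be a cutoff for the lids and $Z=\Dg((1-\chi)\Psi)$. Then $W-Z\in\Vg$. As $\Psi$ vanishes on the lids,
\[
\|Z\|_\ep\le C\big(\ep^{1/2}\sup_z\|W(\cdot,z)\|+\ep\|\nabla W\|\big)\le C(\ep/\delta)^{1/2}K\,.
\]
Testing with $W-Z$ and using \eqref{eq:layer} gives $|\qg(u,W)|\le C_bK^{-3/2}$.

We now move $\mathsf M$ onto $u$ and integrate by parts. Since $U_3$ vanishes on the lids,
\begin{multline*}
2\Re\,\qg(u,W)=\mu\|U_+\|^2-(1+\lambda)\|U_-\|^2+\lambda\|U_3\|^2\\
-\frac12\sum_{j=0,1}\big(\mu\|U_+(\cdot,j)\|^2-(1+\lambda)\|U_-(\cdot,j)\|^2\big)\,.
\end{multline*}
As $\|U_+-u_+\|\le C\delta K\to0$, Lemma \ref{lem:elim} shows that the right-hand side is at least $\mu(1-Cb-o(1))$. It remains to take $b$ small.
\end{proof}

\subsection{Lower bound for the dissipation}
Set $a_j(z)=\la u_+(\cdot,z),w_j\ra$ and $k_j=(\lambda\kappa_j/(2\mu))^{1/2}$.
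\begin{proposition}\label{prop:diss}
For any sequence satisfying \eqref{eq:seq} there exist bounded numbers $\alpha_1$ such that $\|a_1-\alpha_1\cos k_1z\|\to0$, and
\begin{equation}\label{eq:diss}
K^4\ep^2\|\nabla u\|^2\ge\varrho_1\|a_1\|^2+\varrho_2(1-\|a_1\|^2)-o(1)\,.
\end{equation}
\end{proposition}
\begin{proof}
Let $G_j$ and $c_j$ be the coefficients of $G$ and $\mathcal Bu_-$ along $w_j$. Then
\[
G_j'=a_j+c_j\,,\qquad\la u_3,\partial_-w_j\ra=-\kappa_jG_j/2\,,\qquad\sum_j\|c_j\|^2\le CK^{-3}\,.
\]
Set $L=\sqrt\mu\,K^{11/10}$, which tends to infinity. We have
\[
\sum_{\kappa_j>L^2}\|G_j'\|^2\le L^{-1}\|\nabla_hG\|\|\partial_3^2G\|\le CK^{-1/10}\,.
\]
From now on $j$ runs over the indices with $\kappa_j\le L^2$, and a symbol without index denotes the corresponding vector. Thus $\|a\|\to1$, $k_j\le K^{11/10}$ and $k_1\to\infty$. Put $\gamma=e^{i\pi/4}\sqrt\mu/\ep$, so that $cK^2\le|\gamma|\le CK^{9/4}$.

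\paragraph{The scalar equations.}
We apply Lemma \ref{lem:test} to $\tilde G=\sum g_j(z)w_j$, where $g_j\in H^2_0(0,1)$. Here
\begin{gather*}
\|W\|\le CL\|g'\|\,,\qquad\|W_3\|_{L^2(\Gamma)}\le CL^{3/2}\|g'\|\,,\\
\|\nabla^2\tilde G\|_{L^2(\Sigma')}\le C(L^2\|g'\|+\ep L\|g''\|)\,.
\end{gather*}
Apart from $\ep^2\la a',g''\ra$, the viscous terms are $O(K^{-5}L^2\|g'\|)$. Note that $K^{-7/2}L^{3/2}/\mu\le CK^{-27/20}$ and $K^{-8}L|\gamma|/\mu\le CK^{-3}$. Dividing by $i\mu$, we obtain
\[
\Big|\gamma^{-2}\la a',g''\ra+\la a,g'\ra-\sum_jk_j^2\la G_j,g_j\ra\Big|\le CK^{-4/3}\big(\|g'\|+|\gamma|^{-1}\|g''\|\big)\,.
\]
By the Hahn-Banach theorem there exist $r$ and $\tilde r$, with $\|r\|+\|\tilde r\|\le CK^{-4/3}$, such that $A=a-\gamma^{-2}a''-r-\gamma^{-1}\tilde r'$ satisfies $A_j'=-k_j^2G_j$. Hence
\begin{equation}\label{eq:A}
A_j''=-k_j^2(a_j+c_j)\,,\qquad A_j'(0)=A_j'(1)=0\,.
\end{equation}

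\paragraph{The layers at the lids.}
Let $\zeta(z)=\sinh(\gamma(1-z))/\sinh\gamma$, and write
\begin{equation}\label{eq:a}
a=A-A(0)\zeta(z)-A(1)\zeta(1-z)+v\,.
\end{equation}
Then $v\in H^1_0$ and $v-\gamma^{-2}v''=r+\gamma^{-1}\tilde r'+\gamma^{-2}A''$. We take the inner product with $v$. Since $\gamma^2$ is imaginary and $|\gamma|^{-2}\|A''\|\le CK^{-9/5}$, this gives $\|v\|+|\gamma|^{-1}\|v'\|\le CK^{-4/3}$. In particular,
\begin{equation}\label{eq:vs}
K^{11/10}(\|v\|+\|c\|)\to0\,,\qquad|\gamma|^{-1/2}\|v'\|\to0\,.
\end{equation}

\paragraph{The oscillating part.}
Set $\alpha_j=A_j(0)$. Substituting \eqref{eq:a} into \eqref{eq:A}, Duhamel's formula gives
\begin{multline*}
|A_j-\alpha_j\cos k_jz|+|k_j^{-1}A_j'+\alpha_j\sin k_jz|\\
\le Ck_j\Big(\frac{|\alpha_j|+|A_j(1)|}{|\gamma|}+\|v_j\|+\|c_j\|\Big)\,.
\end{multline*}
Let $\varepsilon_j$ denote any sequence whose $\ell^2$ norm is $o(1+\|\alpha\|)$. As $k_j/|\gamma|\to0$ uniformly, \eqref{eq:vs} shows that the right-hand side is $\varepsilon_j$. At $z=1$, where $A_j'$ vanishes, we get $|A_j(1)|=|\alpha_j|+\varepsilon_j$. By \eqref{eq:a}, $\|a_j-\alpha_j\cos k_jz\|=\varepsilon_j$. This proves the first claim, and shows that $\|\alpha\|^2\to2$.

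We now differentiate \eqref{eq:a}. The functions $\sin k_jz$, $\zeta'(z)$ and $\zeta'(1-z)$, once normalized, are asymptotically orthogonal, uniformly in $j$. Furthermore $\|\zeta'\|^2\sim|\gamma|/\sqrt2$. With $d_j^2=k_j^2+2\sqrt2|\gamma|$ we obtain
\[
\|a_j'\|/d_j=|\alpha_j|/\sqrt2+\varepsilon_j=\|a_j\|+\varepsilon_j\,.
\]
By the inequality between the arithmetic and geometric means,
\[
\ep^2d_j^2=\frac{\ep^2\lambda\kappa_j}{2\mu}+2\ep\sqrt{2\mu}\ge\lambda^{1/3}\varrho_jK^{-4}\,.
\]
Since $\|\nabla u\|^2\ge\sum\|a_j'\|^2$ and $\varrho_j\ge\varrho_2$ for $j\ge2$, \eqref{eq:diss} follows.
\end{proof}

\begin{remark}\label{rem:adj}
Let $\mathsf R$ be the reflection $x_2\mapsto-x_2$. The map $u\mapsto\mathsf R\,\overline{u\circ\mathsf R}$ turns $S_\ep^*+i\lambda$ into the operator $S_\ep-i\lambda$ of the reflected cylinder, and $u_+$ into $\overline{u_+\circ\mathsf R}$. Hence Proposition \ref{prop:diss} also holds with $S_\ep^*+i\lambda$ in \eqref{eq:seq}.
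\end{remark}

\subsection{Construction of a quasimode}
\begin{lemma}\label{lem:qm}
There exist $k_0\in4\pi\mathbb N$ of order $K$, $\Lambda_\ep\in\C$ and $W\in\Vg$ such that
\begin{gather*}
K^4\Re\Lambda_\ep\to\varrho_1\,,\qquad1-\Im\Lambda_\ep=\frac{\kappa_1}{2k_0^2}+O(K^{-4})\,,\\
\|W-(w_1\cos k_0z,0,0)\|\to0\,,
\end{gather*}
and such that, for all $u\in\Vg$,
\begin{equation}\label{eq:qm2}
|\sg_{\Lambda_\ep}(W,u)|\le C\big(K^{-5}\|u\|+K^{-4}\|u_-\|+K^{-11/2}\|\nabla u\|\big)\,.
\end{equation}
\end{lemma}
\begin{proof}
Write $w=w_1$ and $\kappa=\kappa_1$. The symbols $\mu$, $\lambda$ and $\gamma$ are redefined in this proof.

\paragraph{The horizontal corrector.}
Set $\varphi_-=\frac12\partial_-^2w$. By the Fredholm alternative there exist $\kappa'\in\C$ and a smooth $\varphi_+$ such that the field $\varphi=(\varphi_+,\varphi_-)$ is tangent to $\partial\mathcal O$ and
\begin{equation}\label{eq:phi}
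\partial_+\Div\varphi+\tfrac\kappa2\varphi_++\kappa'w=0\,.
\end{equation}
Indeed, tangency prescribes the Dirichlet data of $\varphi_+$, and $\partial_+\partial_-=\Delta_h/2$. Multiplying \eqref{eq:phi} by $w$ and integrating by parts twice gives $\kappa'=-\frac12\|\partial_-^2w\|^2$, which is real.

\paragraph{The parameters.}
Choose $k_0=\kappa^{1/6}K+O(1)$ in $4\pi\mathbb N$. Set $\mu_0=\kappa/(2k_0^2)$ and $\gamma=e^{i\pi/4}\sqrt{\mu_0}/\ep$, so that $|\gamma|$ is of order $K^2$. By the contraction principle, the equation
\[
\tan(k/2)=(k/\gamma)\tanh(\gamma/2)
\]
has a solution $k=k_0(1+2/\gamma)+O(K^{-3})$. Define complex numbers $\mu$, $\lambda=1-\mu$ and $\Lambda_\ep$ by
\[
\frac\mu\lambda=\frac\kappa{2k^2}+\frac{\kappa'}{k^4}\,,\qquad\Lambda_\ep=i\lambda+\ep^2k^2\,.
\]
Then $\mu=\mu_0(1-4/\gamma)+c'k_0^{-4}+O(K^{-6})$ with $c'$ a real constant. Hence
\[
\Re\Lambda_\ep=\ep^2k_0^2+2\ep\sqrt\kappa/k_0+O(K^{-6})\,,
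\]
and the assertions on $\Lambda_\ep$ follow.

\paragraph{The residual.}
Let
\[
g=\frac{\sin k(z-\frac12)}k\,,\qquad B=-\cos(k/2)\,\frac{\sinh\gamma(z-\frac12)}{\gamma\cosh(\gamma/2)}\,.
\]
By the choice of $k$, the function $g+B$ and its derivative vanish at $0$ and $1$. Set $\Phi=(w,0)+k^{-2}\varphi$, $U^0=\Dg(g\Phi)$ and $U^1=\Dg(wB,0)$. The differential operator $\mathcal A=-\ep^2\Delta+e_3\times{}-\Lambda_\ep$ acts as
\[
\mathcal AU=-\ep^2(\Delta+k^2)U+i\big(\mu U_+,-(1+\lambda)U_-,-\lambda U_3\big)\,.
\]
With $p^0=-i\lambda k^{-2}g'\Div\Phi$, the definition of $\varphi_-$ and \eqref{eq:phi} give, uniformly,
\[
\mathcal AU^0-\nabla p^0=\big(O(K^{-6}),O(K^{-4}),O(K^{-6})\big)\,.
\]

Next, $B''=\gamma^2B$, $\|B'\|\le C/K$ and $\ep^2\gamma^2=i\mu_0$. Hence the first component of $\mathcal AU^1$ is $O(K^{-4})wB'$, and the second vanishes. The third is $c''B\,\partial_-w$, with $c''$ a bounded constant. It equals $\partial_3p^1$, where $p^1=c''\gamma^{-2}B'\partial_-w$. Therefore $\|\mathcal AU^1-\nabla p^1\|\le CK^{-5}$.

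\paragraph{The boundary conditions.}
Let $\chi$ be a cutoff for $\Gamma$ that depends only on the distance to $\partial\mathcal O$, and let $\tilde\chi(z)$ be a cutoff for the lids. Set
\[
W=\Dg\big(\chi\,(w(g+B),0)+k^{-2}\chi\tilde\chi\,g\varphi\big)\in\Vg\,.
\]
The field $Z=U^0+U^1-W$ vanishes outside $\Sigma$. In $\Sigma'$ we have $w=O(\ep)$ and $\varphi\cdot\nabla\chi=O(1)$. Moreover $|g|+|B|\le C/K$ everywhere, and $|g|\le CK^{-2}$ within distance $\ep$ of the lids. It follows that $|Z|+\ep|\nabla Z|\le C/K$, and hence $\|Z\|_\ep\le CK^{-5/2}$. Since $\sg_{\Lambda_\ep}(U,u)=\la\mathcal AU-\nabla p,u\ra$ for smooth $U$ and $p$, \eqref{eq:qm2} follows from \eqref{eq:layer}. The form of $W$ follows from $k-k_0\to0$ and $\|U^1\|\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cyl}}
If $\|u\|=1$, then $\|(S_\ep-i\lambda)u\|\ge\ep^2\|\nabla u\|^2$. Proposition \ref{prop:diss} therefore gives $\liminf K^4R_\ep^{-1}\ge\varrho_1$. Since $R_\ep^{-1}\le\inf\Re\,\sigma(S_\ep)$, it suffices to prove the following: for any fixed $0<\varrho<\varrho_2-\varrho_1$ and all small $\ep$, the disk $|\Lambda-\Lambda_\ep|\le\varrho K^{-4}$ contains an eigenvalue of $S_\ep$.

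We first show that
\begin{equation}\label{eq:circ}
\|(S_\ep-\Lambda)^{-1}\|\le CK^4\qquad\text{for }|\Lambda-\Lambda_\ep|=\varrho K^{-4}\,.
\end{equation}
Otherwise, along a sequence, there exist $\Lambda$ on this circle and $u$ of norm $1$ such that $\|(S_\ep^*-\bar\Lambda)u\|=o(K^{-4})$. Then
\begin{equation}\label{eq:up}
K^4\ep^2\|\nabla u\|^2\le\varrho_1+\varrho+o(1)\,,
\end{equation}
and $\|u_-\|\to0$ by \eqref{eq:q}. From \eqref{eq:qm2} we get
\[
(\Lambda-\Lambda_\ep)\la W,u\ra=\sg_{\Lambda_\ep}(W,u)-\sg_\Lambda(W,u)=o(K^{-4})\,,
\]
so that $\la\cos k_0z,a_1\ra\to0$. We apply Proposition \ref{prop:diss} with $\lambda=\Im\Lambda$, as allowed by Remark \ref{rem:adj}. By Lemma \ref{lem:qm} we have $k_1=k_0+O(1/K)$, and hence $\|a_1\|\to0$. Now \eqref{eq:diss} contradicts \eqref{eq:up}. This proves \eqref{eq:circ}.

Suppose that, along a sequence, the disk contains no eigenvalue. By the maximum principle, \eqref{eq:circ} then holds at $\Lambda_\ep$, and $u=K^{-4}(S_\ep^*-\bar\Lambda_\ep)^{-1}W$ is bounded in $L^2$. The real and imaginary parts of $\sg_{\Lambda_\ep}(u,u)=O(K^{-4})$ give $\|\nabla u\|\le CK$ and $\|u_-\|\le C/K$. By \eqref{eq:qm2},
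\[
K^{-4}\|W\|^2=\sg_{\Lambda_\ep}(W,u)=o(K^{-4})\,.
\]
This is impossible, since $\|W\|^2\to1/2$. The two limits in the theorem follow, and \eqref{eq:TR} gives the order of $T_\ep$.\qed

\end{document}
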